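\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\fin}{\hfill\rule{2.5mm}{2.5mm}\medskip}
\newtheorem{theo}{THEOREM}[section]
\newtheorem{lem}[theo]{LEMMA}
\newtheorem{pro}[theo]{PROPOSITION}
\newtheorem{cor}[theo]{COROLLARY}
\numberwithin{equation}{section}

\title{The Osgood condition and the blow-up rate for sign-changing
solutions of perturbed semilinear heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study sign-changing solutions of
$u_t=\Delta u+K(x,t)|u|^{p-1}u$ in $\R^N$, $N\ge2$, with a Sobolev
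subcritical exponent. We show that blow-up is of type I for all positive
coefficients $K$ with a given modulus of continuity if and only if this
modulus satisfies the Osgood condition. When it does not, we construct
solutions which blow up everywhere, faster than any prescribed rate. We also
show that $r=\frac{p+1}2$ is the exact threshold for lower order terms
$a(x,t)|u|^{r-1}u$. Thus, unlike for positive solutions, the type I estimate
is not stable under perturbations which disappear by scaling.
\end{abstract}

\section{Introduction}

We are interested in the blow-up rate of real-valued solutions of the
semilinear heat equation
\begin{equation}\label{eq}
u_t=\Delta u+K(x,t)|u|^{p-1}u+g(x,t,u,\nabla u),\qquad
(x,t)\in\R^N\times(0,T),
\end{equation}
where $T<\infty$ and
\begin{equation}\label{sub}
p>1,\qquad (N-2)p<N+2.
\end{equation}
The perturbation is measured by a modulus of continuity $\mu$, by which we
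mean a continuous, concave, increasing function on $[0,\infty)$ with
$\mu(0)=0$. The function
$$\sigma(z)=z\,\mu(1/z),\qquad z>0,$$
is then nondecreasing. We take Borel functions $K$ and $g$ such that, for
some $M\ge1$ and $1\le q<\frac{2p}{p+1}$,
$$(H_K)\qquad M^{-1}\le K\le M,\qquad |K(x,t)-K(x,t')|\le\mu(|t-t'|)
\quad\mbox{for } t,t'\in[0,T],$$
$$(H_g)\qquad |g(x,t,u,\xi)|\le M\min\big(Z\sqrt{\sigma(Z)},\,Z^q\big),
\qquad Z=1+|u|^{\frac{p+1}2}+|\xi|.$$
A solution is a function $u$ which satisfies the Duhamel formula and such
that $u$ and $\nabla u$ are bounded on $\R^N\times[0,T']$ for every $T'<T$.
It blows up at time $T$ if it is unbounded. The blow-up is of type I if it
is no faster than for the ordinary differential equation $v'=v^p$, that is,
\begin{equation}\label{typeI}
\limsup_{t\to T}\,(T-t)^{\frac1{p-1}}\|u(t)\|_{L^\infty}<\infty,
\end{equation}
and of type II otherwise.

\medskip
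The choice $(K,g)\equiv(1,0)$ gives the model equation
\begin{equation}\label{model}
u_t=\Delta u+|u|^{p-1}u.
\end{equation}
Under (\ref{sub}), Giga and Kohn \cite{GK} proved (\ref{typeI}) for
(\ref{model}) when $u\ge0$ or $(3N-4)p<3N+8$. Giga, Matsui and Sasayama
\cite{GMS} obtained it for all solutions, and Miura, Takahashi and Zhanpeisov
\cite{MTZ} recently treated non-convex domains. Some nonlinearities which
depend on $u$ only and are not homogeneous were handled by Nguyen \cite{N}
and by Hamza and Zaag \cite{HZ2}. Condition (\ref{sub}) is essential: see
Schweyer \cite{S} for type II blow-up in a critical case, and Quittner and
Souplet \cite{QS} for every supercritical exponent.

For nonnegative solutions, estimate (\ref{typeI}) is very robust. The
rescaling method of Pol\'a\v cik, Quittner and Souplet \cite{PQS}, together
with the Liouville theorem of Quittner \cite{Q}, only needs the perturbation
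to disappear in the scaling limit. This is the case if $K$ is uniformly
continuous and $|g|\le MZ^q$. A similar approach is available for
one-dimensional or radial solutions with a bounded number of sign changes
(Bartsch, Pol\'a\v cik and Quittner \cite{BPQ}). For general sign-changing
solutions there is no Liouville theorem, since (\ref{model}) has periodic
steady states, and the proofs of (\ref{typeI}) rely on the gradient
structure. As far as we know, it has remained open whether (\ref{typeI}) is
just as robust for these solutions.

\medskip
We show that it is not, and we find the exact threshold. It is given by the
Osgood condition
\begin{equation}\label{osg}
\int_0^1\frac{dh}{\mu(h)}=\int_1^\infty\frac{dz}{z\,\sigma(z)}=+\infty.
\end{equation}
We begin with its sufficiency.

\begin{theo}[Blow-up rate under the Osgood condition]\label{t1}
Let $N\ge1$ and assume (\ref{sub}), $(H_K)$, $(H_g)$ and (\ref{osg}). Then
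every solution of (\ref{eq}) satisfies
$$\limsup_{t\to T}\,(T-t)^{\frac1{p-1}}\|u(t)\|_{L^\infty}\le C(N,p,q,M).$$
\end{theo}

Our main result is the converse.

\begin{theo}[Type II blow-up without the Osgood condition]\label{t2}
Let $N\ge2$ and $p>1$. Let $\mu$ be a modulus of continuity for which
(\ref{osg}) fails, and let $\Phi:(0,\infty)\to(0,\infty)$ be any
nonincreasing function. Then there exist $T>0$, a coefficient
$K:\R^N\times[0,T]\to[\frac12,\frac32]$ and a classical solution $u$ of
(\ref{eq}) with $g\equiv0$, both $2\pi$-periodic in each space variable, with
the following properties.

\noindent i) We have $K(\cdot,T)\equiv1$, and
$|K(x,t)-K(x',t')|\le\mu(|x-x'|+|t-t'|)$ on $\R^N\times[0,T]$.

\noindent ii) For every ball $\mathcal B\subset\R^N$ and all $t$ close enough
to $T$,
$$\sup_{\mathcal B}u(t)\ge\Phi(T-t),\qquad
\inf_{\mathcal B}u(t)\le-\Phi(T-t).$$

\noindent iii) The same function $u$ solves
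$$u_t=\Delta u+|u|^{p-1}u
+a(x,t)\,|u|^{\frac{p-1}2}u\,\sqrt{\sigma\big(1+|u|^{\frac{p+1}2}\big)},$$
where $a:\R^N\times[0,T]\to[-1,1]$ is continuous, and vanishes at $t=T$ and
wherever $|u|\le1$.
\end{theo}

\begin{cor}[Two thresholds]\label{c1}
Let $N\ge2$ and assume (\ref{sub}).

\noindent i) Let $g\equiv0$ and $M^{-1}\le K\le M$. If $K$ is log-Lipschitz
in $t$, uniformly in $x$, then blow-up is always of type I. On the other
hand, type II blow-up occurs for some $K$ which belongs to
$C^{0,\alpha}(\R^N\times[0,T])$ for every $\alpha<1$.

\noindent ii) Let $1\le r<p$. Blow-up for
$u_t=\Delta u+|u|^{p-1}u+a(x,t)|u|^{r-1}u$ is of type I for all solutions
and all bounded continuous $a$ if and only if $r\le\frac{p+1}2$.
\end{cor}

Indeed, the positive statements follow from Theorem \ref{t1} with
$\mu(h)=h|\log h|$ near $0$, and the negative ones from Theorem \ref{t2} with
$\mu(h)=h|\log h|^2$ near $0$. In the latter case $\sqrt{\sigma(z)}=\log z$
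for large $z$, so that the last term in iii) has the form required in the
corollary for every $r>\frac{p+1}2$.

\medskip
\noindent{\bf Remarks:}
\begin{enumerate}
\item Theorem \ref{t1} requires no regularity of $K$ in $x$, whereas the
coefficient of Theorem \ref{t2} has the modulus $\mu$ in all variables.
\item Our examples are periodic in space, use two space variables, and have
coefficients which depend on time. We do not decide whether type II blow-up
can occur for decaying data, for $N=1$, or for an autonomous term such as
$g=\pm|\nabla u|^q$ with $1<q<\frac{2p}{p+1}$.
\end{enumerate}

The proof of Theorem \ref{t1} starts from an energy with a Gaussian weight,
as in \cite{GK}. To absorb the perturbation, we add a virial term with a
time-dependent coefficient and multiply by an integrating factor. This device
is due to Hamza and Zaag \cite{HZ1}, who used it for perturbed wave
equations. Our Gaussian is wider than the heat kernel, which allows us never
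to differentiate $K$ in $x$. We regularize $K$ in time at a scale which
depends on the size of $u$, much as Colombini, De Giorgi and Spagnolo
\cite{CDS} did for linear hyperbolic equations.

The solution of Theorem \ref{t2} stays close to steady states of
(\ref{model}) at all times. At step $j$, stripes of frequency $2^{j-1}$ in
one direction are converted into stripes of frequency $2^j$ in the orthogonal
direction. Alternating directions in order to raise the frequency is the
scheme of the counterexamples of Pli\'s \cite{P} and Miller \cite{Mi} to
unique continuation; see Del Santo and Prizzi \cite{DP} for the role of
(\ref{osg}) in backward uniqueness. In these linear problems, one passes from
one direction to the other by superposition. Here we need a curve of exact
doubly periodic steady states which joins the two families of stripes, and
the sharpness of the result comes from the fact that this curve has finite
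length.

\medskip
We prove Theorem \ref{t1} in Section 2 and Theorem \ref{t2} in Section 3. The
two sections are independent. In both of them, $f(u)=|u|^{p-1}u$.

\section{A Lyapunov functional and the blow-up rate for equation (\ref{eq})}

We proceed in two parts:
\begin{itemize}
\item We construct a functional which decreases up to an explicit error, and
we bound it from below.
\item We use it to estimate the time that $u$ needs to pass from one level to
another, and we deduce Theorem \ref{t1}.
\end{itemize}
In this section, the hypotheses of Theorem \ref{t1} hold and $u$ blows up at
time $T$. The letters $c,C$ denote positive constants which depend only on
$(N,p,q,M)$. We set
$$\gamma=\frac{p+1}{p-1},\qquad \nu=\frac12\Big(\gamma-\frac N2\Big),\qquad
e(u)=|\nabla u|^2+|u|^{p+1}.$$
Condition (\ref{sub}) means that $\nu>0$. By parabolic regularity, $u_t$ and
$\nabla^2u$ are locally square integrable, uniformly in $x$, on compact
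subintervals of $(0,T)$. This justifies the computations below.

\subsection{Construction of the functional}

Let $\Sigma>0$. We say that $u$ has \emph{defect $\Sigma$} on
$[t_0,T_0]\subset(0,T)$ if, on this interval, we can write
$u_t=\Delta u+\widetilde Kf(u)+h$ with
\begin{equation}\label{defect}
M^{-1}\le\widetilde K\le M,\qquad |\widetilde K_t|\le\Sigma,\qquad
h^2\le\Sigma\,e(u)+\Sigma^{\gamma+1}.
\end{equation}
Assume that this holds, and fix
$$\theta=\frac{p+3}{4(p+1)},\qquad d=\frac{p-1}{4(p+1)M},\qquad
b=\frac d{16},\qquad C_0=\frac{12}d.$$
For $x_0\in\R^N$, $\lambda\in\{\nu,4\nu\}$ and $\tau=T_0-t$, we define
$$\rho=e^{-b|x-x_0|^2/\tau},\qquad \Gamma=\frac\lambda\tau+C_0\Sigma,\qquad
\omega=\Gamma+\frac{b|x-x_0|^2}{\tau^2},$$
\begin{equation}\label{H}
E_\lambda(t)=\int\Big(\frac12|\nabla u|^2-\frac{\widetilde K}{p+1}|u|^{p+1}
-\frac\theta2\,\omega u^2\Big)\rho\,dx,\qquad
H_\lambda(t)=\tau^\lambda e^{C_0\Sigma\tau}E_\lambda(t).
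\end{equation}

\begin{lem}\label{lyap}
For almost every $t\in(t_0,T_0)$,
\begin{equation}\label{dH}
H_\lambda'\le-c\,\tau^\lambda\int\Big(u_t^2+\frac{e(u)}\tau\Big)\rho\,dx
+C\tau^{\lambda-2\nu-1}e^{2C_0\Sigma\tau}.
\end{equation}
Moreover, $H_\nu(t)\ge-C\tau^{-\nu}$ whenever $\Sigma\tau\le1$.
\end{lem}

\pf We multiply the equation by $u_t\rho$ and by $u\omega\rho$, and integrate
by parts. Since $\rho_t=(\Gamma-\omega)\rho$ and
$\frac12-\theta=\theta-\frac1{p+1}=Md$, we find
$$E_\lambda'-\Gamma E_\lambda=-\int u_t^2\rho
-Md\int\big(|\nabla u|^2+\widetilde K|u|^{p+1}\big)\omega\rho+I_1+I_2+I_3,$$
where
\begin{gather*}
I_1=\int u_t\,(h\rho-\nabla\rho\cdot\nabla u),\qquad
I_2=-\frac1{p+1}\int\widetilde K_t|u|^{p+1}\rho-\theta\int uh\,\omega\rho,\\
I_3=\frac\theta2\int u^2\,(\Gamma-\partial_t-\Delta)(\omega\rho).
\end{gather*}
We have $|\nabla\rho|^2\le4b\,\omega\rho^2$. From $\omega\ge\nu/\tau$ we also
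get $|\Delta\rho|\le C\omega\rho$, $|\nabla\omega|^2\le C\omega^3$ and
$|\omega_t|+|\Delta\omega|\le C\omega^2$. Therefore
\begin{align*}
I_1&\le\frac12\int u_t^2\rho+\int h^2\rho+4b\int|\nabla u|^2\omega\rho,\\
I_2+I_3&\le\Sigma\int|u|^{p+1}\rho+\int h^2\rho+C\int u^2\omega^2\rho.
\end{align*}
We now use (\ref{defect}), the bound $4b\,\omega+3\Sigma\le\frac d2\omega$,
and Young's inequality in the form
$C\omega u^2\le\frac d4|u|^{p+1}+C'\omega^\gamma$. This gives
$$E_\lambda'-\Gamma E_\lambda\le-\frac12\int u_t^2\rho
-\frac d4\int e(u)\,\omega\rho+C\int\omega^{\gamma+1}\rho.$$
The last integral is at most
$C\tau^{-2\nu-1}(1+\Sigma\tau)^{\gamma+1}\le
C\tau^{-2\nu-1}e^{C_0\Sigma\tau}$. Since
$H_\lambda'=\tau^\lambda e^{C_0\Sigma\tau}(E_\lambda'-\Gamma E_\lambda)$, we
obtain (\ref{dH}).

As $T_0<T$, the functions $u$ and $\nabla u$ are bounded up to time $T_0$.
Hence $H_{4\nu}(t)=O(\tau^{4\nu+\frac N2-1})$ as $t\to T_0$, and this tends
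to $0$ because $4\nu+\frac N2-1=2\nu+\gamma-1>0$. If $\Sigma\tau\le1$, we
integrate (\ref{dH}) with $\lambda=4\nu$ from $t$ to $T_0$ and get
$H_{4\nu}(t)\ge-C\tau^{2\nu}$. Since $\omega$ increases with $\lambda$, it
follows that $E_\nu\ge E_{4\nu}\ge-C\tau^{-2\nu}$, which is the last claim.
\fin

\subsection{The time between two levels}

The function $t\mapsto\|u(t)\|_{L^\infty}$ is continuous. For
$A>\max(1,\|u(0)\|_{L^\infty})$, let $t(A)$ be the first time at which it
equals $A$. Then $t(A)$ increases to $T$ as $A\to\infty$.

Let $G$ be the supremum of $|\nabla u|$ on $\R^N\times[0,t(A)]$. On this set,
$|u_t-\Delta u|\le C(A^p+G^q)$. The Duhamel formula on time intervals of
length at most $\delta$ gives
$$G\le\|\nabla u(0)\|_{L^\infty}+C\delta^{-1/2}A+C\delta^{1/2}(A^p+G^q)
\quad\mbox{for all }\delta>0.$$
We optimize in $\delta$ and use $q<2$ and $\frac1{2-q}\le\frac{p+1}2$. We
obtain $A_0$, depending on $u$, such that
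\begin{equation}\label{grad}
|\nabla u|\le CA^{\frac{p+1}2}\quad\mbox{on }\R^N\times[0,t(A)],
\quad\mbox{for all }A\ge A_0.
\end{equation}

\begin{pro}\label{key}
There exist $B\ge1$ and $C_1\ge1$, depending only on $(N,p,q,M)$, with the
following property. Let $A_0\le A'<A$, $\ell=(A')^{p-1}$ and $D=t(A)-t(A')$.
Assume that $t(A)+BA^{1-p}<T$, and that $u$ has defect $\Sigma\le\ell$ on
$[t(A'),t(A)+BA^{1-p}]$. Then
\begin{equation}\label{keyineq}
\frac A{A'}\le C_1(1+\ell D)^{C_1}e^{C_1\Sigma D}.
\end{equation}
\end{pro}

\pf It is enough to show that, for $B$ large, the inequality
\begin{equation}\label{contra}
(B\ell A^{1-p})^\nu(1+\ell D)^\gamma e^{2C_0\Sigma D}\le1
\end{equation}
is impossible. Assume (\ref{contra}) and let $0<\tau_1\le BA^{1-p}$, so that
$\Sigma\tau_1\le\ell\tau_1\le1$. We apply Lemma \ref{lyap} with $t_0=t(A')$
and $T_0=t(A)+\tau_1$, and we write $\tau_0=D+\tau_1$. By (\ref{grad}) at
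level $A'$, the identity $\nu+\frac N2=\gamma-\nu$, and (\ref{contra}),
$$H_\nu(t_0)\le C\tau_0^{\gamma-\nu}\ell^\gamma e^{C_0\Sigma\tau_0}
\le C\ell^\nu(1+\ell D)^\gamma e^{C_0\Sigma D}\le C\tau_1^{-\nu}.$$
Splitting the next integral at $\tau=1/\Sigma$, we also get
$$\int_{\tau_1/2}^{\tau_0}\tau^{-\nu-1}e^{2C_0\Sigma\tau}d\tau
\le C\tau_1^{-\nu}+C\Sigma^\nu e^{2C_0\Sigma D}\le C\tau_1^{-\nu}.$$
We integrate (\ref{dH}) from $t_0$ to $t(A)+\tau_1/2$ and use the lower bound
on $H_\nu$ at the final time. This yields
$$\int_{t(A)}^{t(A)+\tau_1/2}\int_{|x-x_0|^2\le\tau_1}
\Big(u_t^2+\frac{|u|^{p+1}}{\tau_1}\Big)dx\,dt\le C\tau_1^{-2\nu}.$$
For $w(y,s)=A^{-1}u\big(x_0+A^{\frac{1-p}2}y,\,t(A)+A^{1-p}s\big)$ and
$\tau_1=RA^{1-p}$, we deduce that
\begin{equation}\label{morrey}
\int_0^{R/2}\int_{|y|\le1}\Big(w_s^2+\frac{|w|^{p+1}}R\Big)dy\,ds
\le CR^{-2\nu}\quad\mbox{for all }R\in[1,B].
\end{equation}
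Choose $x_0$ such that $|w(0,0)|\ge\frac12$, and let $\|\cdot\|$ be the $L^2$
norm on the unit ball. By (\ref{grad}), $\|w(0)\|\ge c$. By (\ref{morrey}),
there is $s\in(0,R/2)$ with $\|w(s)\|\le CR^{-\frac{2\nu}{p+1}}$. By
(\ref{morrey}) with $B$ in place of $R$, we have
$\|w(s)-w(0)\|\le CR^{1/2}B^{-\nu}$. Hence
$$c\le CR^{-\frac{2\nu}{p+1}}+CR^{1/2}B^{-\nu}.$$
This is false if we fix first $R$ and then $B\ge R$ large enough.
\fin

\noindent{\bf Proof of Theorem \ref{t1}.}
Let $\Lambda=2C_1(1+B)^{C_1}e^{C_1B}$. We call a level $A$ \emph{fast} if
$$t(\Lambda A)-t(A)\le BA^{1-p}.$$

\noindent{\it Step 1: There are arbitrarily large fast levels.}
We first claim that, for $A$ large, $u$ has defect
$\Sigma(A)=1+8M^2\sigma(A^p)$ on compact subintervals of $(0,t(\Lambda A)]$.
Extend $K$ by $K(x,T)$ for $t>T$, let $\eta=A^{-p}$, and let
$\widetilde K(x,t)$ be the average of $K(x,\cdot)$ over $[t,t+\eta]$. Then
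$|\widetilde K_t|\le\mu(\eta)/\eta=\sigma(A^p)$, and for $A$ large,
$$|(K-\widetilde K)f(u)|^2\le\mu(\eta)^2(\Lambda A)^{p-1}|u|^{p+1}
\le\sigma(A^p)|u|^{p+1}.$$
By (\ref{grad}), we have $Z\le A^p$ for $A$ large, so that
$g^2\le3M^2\sigma(A^p)(1+e(u))$. Thus $h=(K-\widetilde K)f(u)+g$ satisfies
(\ref{defect}), and the claim follows.

Suppose now that no large level is fast. Set $L=4(1+C_1(p-1))$,
$A_n=\exp(L^n)$, $\Sigma_n=\Sigma(A_n)$ and $D_n=t(A_n)-t(A_{n-1})$. If $n$
is large and $\Sigma_n\le A_{n-1}^{p-1}$, Proposition \ref{key} applies to
$(A',A)=(A_{n-1},A_n)$ and gives
$$L^n-L^{n-1}\le\log C_1+C_1\log(1+T)+C_1(p-1)L^{n-1}+C_1\Sigma_nD_n,$$
hence $L^n\le2C_1\Sigma_nD_n$. Consequently, for all large $n$,
$$\frac{L^n}{\Sigma_n}\le2C_1D_n+L^nA_{n-1}^{1-p}.$$
Since $\sum D_n\le T$ and $\sigma(A_n^p)\ge\sigma(1)>0$, the series
$\sum L^n/\sigma(A_n^p)$ converges. But the integral of
$\frac1{z\sigma(z)}$ over $[A_n^p,A_{n+1}^p]$ is at most
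$pL^{n+1}/\sigma(A_n^p)$. This contradicts (\ref{osg}).

\medskip
\noindent{\it Step 2: If $A$ is large and fast, then $\Lambda A$ is fast.}
Otherwise, the interval $[t(A),t(\Lambda A)+B(\Lambda A)^{1-p}]$ is contained
in $(0,t(\Lambda^2A)]$ and has length at most $2BA^{1-p}$. On this interval
we take $\widetilde K(x,t)=K(x,t(A))$. By (\ref{grad}) and $(H_g)$,
$$|h|\le\mu(2BA^{1-p})(\Lambda^2A)^p+CA^{\frac{q(p+1)}2}\le A^p$$
for $A$ large. Since $(p-1)(\gamma+1)=2p$, the solution has defect $A^{p-1}$
there. Proposition \ref{key}, applied to the levels $A$ and $\Lambda A$,
gives $\Lambda\le C_1(1+B)^{C_1}e^{C_1B}$, a contradiction.

\medskip
\noindent{\it Step 3: Conclusion.}
There is thus a level $A$ such that $\Lambda^nA$ is fast for all $n\ge0$.
Summing a geometric series, we get $T-t(\Lambda^nA)\le C(\Lambda^nA)^{1-p}$.
For $t\in[t(\Lambda^nA),t(\Lambda^{n+1}A)]$, it follows that
$\|u(t)\|_{L^\infty}\le\Lambda^{n+1}A\le C(T-t)^{-\frac1{p-1}}$. Theorem
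\ref{t1} is proved.
\fin

\section{Construction of type II blow-up solutions}

It suffices to prove Theorem \ref{t2} for $N=2$, since $K$ and $u$ may be
taken independent of $x_3,\dots,x_N$. There are three parts:
\begin{itemize}
\item We join vertical stripes to horizontal stripes by a Lipschitz curve of
steady states.
\item We move slowly along this curve to build an approximate solution.
\item We correct it into an exact solution, which defines the coefficient
$K$.
\end{itemize}
From now on, $c$ and $C$ depend only on $p$. We write
$\kappa=\frac2{p-1}$ and $\T=\R/2\pi\mathbb Z$.

\subsection{A curve of steady states}

Let $\cS$ be the space of functions $U(y_1,y_2)$ on $\T^2$ which are even in
each variable and satisfy $U(y_1+\pi,y_2+\pi)=-U(y_1,y_2)$. We consider the
equation
\begin{equation}\label{cell}
F(\alpha,U):=\alpha^2\partial_1^2U+\partial_2^2U+f(U)=0,\qquad
\alpha>0,\quad U\in\cS,
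\end{equation}
and the linearized operator $\cL=\alpha^2\partial_1^2+\partial_2^2+f'(U)$.
The map $F$ is $C^1$ from $(0,\infty)\times(W^{2,4}\cap\cS)$ to $L^4\cap\cS$,
and $\cL$ is symmetric and Fredholm of index $0$. Let
$\beta=\min(\frac12,p-1)$. By Schauder estimates, bounds on $\alpha$,
$1/\alpha$ and $\|U\|_{L^\infty}$ imply a bound in $C^{3,\beta}$ for
solutions of (\ref{cell}).

The nonzero solutions of $W''+f(W)=0$ are periodic, and they differ only by
scaling and translation. Let $W$ be the even one with minimal period $2\pi$
and $W(0)>0$. It satisfies $W(y+\pi)=-W(y)$ and $W'(y)\le-c\sin y$ on
$[0,\pi]$. Equation (\ref{cell}) has two branches of stripes,
\begin{equation}\label{stripes}
\big(\alpha,\alpha^\kappa W(y_1)\big)\quad\mbox{and}\quad
\big(\alpha,W(y_2)\big),\qquad\alpha>0,
\end{equation}
which are exchanged by the symmetry
$(\alpha,U)\mapsto(1/\alpha,\alpha^{-\kappa}U(y_2,y_1))$ of (\ref{cell}). Let
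$\alpha_*^2>0$ be the largest eigenvalue of $\partial_y^2+f'(W)$ on $\T$, and
let $\psi>0$ be a corresponding eigenfunction. It is even and
$\pi$-periodic. We set
$$P_1=\big(1/\alpha_*,\alpha_*^{-\kappa}W(y_1)\big),\qquad
P_2=\big(\alpha_*,W(y_2)\big).$$

\begin{pro}[A connection between the two branches]\label{curve}
There is a Lipschitz path $[0,1]\to(0,\infty)\times C^1(\T^2)$ from $P_1$ to
$P_2$ which consists of solutions of (\ref{cell}) with $U(0)>0$.
\end{pro}

The path will be found in the closure of the set $\cM$ of solutions of
(\ref{cell}) such that
$$\partial_1U<0\ \mbox{ in }(0,\pi)\times\T,\qquad
\partial_2U<0\ \mbox{ in }\T\times(0,\pi).$$
Following monotonicity along a bifurcating branch is a classical technique,
see for instance Dancer \cite{Da}. Since $\cL\partial_iU=0$, and
$\partial_iU=0$ for $y_i\in\{0,\pi\}$, Hopf's lemma shows that $\cM$ is
relatively open in the set of solutions. The next lemma is the main point. By
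the implicit function theorem, it shows that $\cM$ is a one-dimensional $C^1$
manifold.

\begin{lem}\label{onto}
The differential of $F$ with respect to $(\alpha,U)$ is onto at every point
of $\cM$.
\end{lem}

\pf If not, there is $\phi\in\cS$, $\phi\not\equiv0$, such that $\cL\phi=0$
and $\int\phi\,\partial_1^2U=0$. By elliptic regularity, $\phi\in C^2$. Since
$\cL U=(p-1)f(U)$, we have $\int\phi f(U)=0$, and then
$\int\phi\,\partial_2^2U=0$ by (\ref{cell}). We rescale the first variable so
that $\cL=\Delta+f'(U)$, and we work in the rectangle
$\mathcal R=(0,\pi/\alpha)\times(0,\pi)$. The functions $U$ and $\phi$ are
even across the sides of $\mathcal R$ and odd with respect to its center.

For $i=1,2$, the function $G_i=-\partial_iU$ is positive in $\mathcal R$ and
satisfies $G_i\Delta\phi=\phi\Delta G_i$. Hence there is a function $h_i$,
vanishing at the center of $\mathcal R$, such that
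\begin{equation}\label{stream}
\nabla h_i=G_i\nabla^\perp\phi-\phi\nabla^\perp G_i,\qquad
\nabla^\perp=(-\partial_2,\partial_1).
\end{equation}
The right-hand side is even with respect to the center, so $h_i$ is odd. On
the horizontal sides we have $\partial_2\phi=\partial_2G_1=0$, so $h_1$ is
constant on each of them. The two constants are opposite, by oddness. They
are also equal, because $G_1$ vanishes on the vertical sides and therefore
$$\int_{\mathcal R}\partial_2h_1
=\int_{\mathcal R}(G_1\partial_1\phi-\phi\,\partial_1G_1)
=2\int_{\mathcal R}\phi\,\partial_1^2U=0.$$
Thus $h_1=0$ on the horizontal sides. In the same way, $h_2=0$ on the
vertical sides. So $\min(h_1,h_2)\le0$ on $\partial\mathcal R$, while
$\phi=h_1=h_2=0$ at the center. It follows that the maximum of
$\min(h_1,h_2)$ over the compact set $\{\phi=0\}\cap\overline{\mathcal R}$ is
attained at an interior point $z_0$.

We now use the theorem of Hartman and Wintner \cite{HW}: if
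$\phi\not\equiv0$ satisfies $|\Delta\phi|\le\mbox{const}\,|\phi|$ in a planar
domain and $\phi(z_0)=0$, then there is a nonzero homogeneous harmonic
polynomial $P$ in $z-z_0$, of degree $n\ge1$, such that $\phi=P+o(r^n)$ and
$\nabla\phi=\nabla P+o(r^{n-1})$ as $r=|z-z_0|\to0$. In suitably rotated
polar coordinates, $P=c_0r^n\cos n\varphi$ with $c_0>0$. Integrating
(\ref{stream}) along rays, we obtain
$$h_i=h_i(z_0)+G_i(z_0)\,c_0r^n\sin n\varphi+o(r^n),\qquad i=1,2.$$
For small $r$, the function $\phi$ changes sign on the arc
$\frac\pi4\le n\varphi\le\frac{3\pi}4$, while $h_i>h_i(z_0)$ on this arc for
$i=1,2$. This contradicts the choice of $z_0$.
\fin

\begin{lem}\label{compact}
The closure $\overline\cM$ is a compact subset of $(0,\infty)\times C^3$, and
$\overline\cM\subset\cM\cup\{P_1,P_2\}$.
\end{lem}

\pf Let $(\alpha,U)\in\cM$. By monotonicity and symmetry,
$A:=U(0)=\|U\|_{L^\infty}$. The function
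$V(x)=A^{-1}U(\alpha A^{-1/\kappa}x_1,A^{-1/\kappa}x_2)$ solves
$\Delta V+f(V)=0$, satisfies $|V|\le V(0)=1$, and has half-periods
$l_1=\pi A^{1/\kappa}/\alpha$ and $l_2=\pi A^{1/\kappa}$. For compactness, it
suffices to show that $c\le l_i\le C$.

We test the equation of $\partial_iV$ with $\partial_iV$ on
$(0,l_1)\times(0,l_2)$. Poincar\'e's inequality in $x_i$ gives
$(\pi/l_i)^2\le p$, which is the lower bound.

Suppose that $l_2\to\infty$ along a sequence; the case of $l_1$ is symmetric.
Since $-\partial_2V$ is a positive solution of the linearized equation in
$\R\times(0,l_2)$, we have
\begin{equation}\label{stable}
p\int|V|^{p-1}\xi^2\le\int|\nabla\xi|^2
\end{equation}
for all test functions $\xi$ supported in this strip. A subsequence converges
locally to an entire solution, still denoted by $V$, with $|V|\le V(0)=1$. It
is even in $x_2$, nonincreasing in $x_2>0$, and satisfies (\ref{stable}) in
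the upper half-plane. The function
$V_\infty(x_1)=\lim_{x_2\to\infty}V(x_1,x_2)$ then satisfies (\ref{stable})
in all of $\R^2$. Taking logarithmic cut-off functions, for which
$\int|\nabla\xi|^2\to0$, we get $V_\infty\equiv0$. Hence $V$ is nonnegative
and superharmonic in $\R^2$, and so $V\equiv1$, which is not a solution. This
proves the upper bound.

Finally, let $(\alpha,U)\in\overline\cM\setminus\cM$. By the strong maximum
principle, $\partial_1U\equiv0$ or $\partial_2U\equiv0$. In the first case,
$U$ is a nonzero even function of $y_2$, nonincreasing on $(0,\pi)$, so
$U=W(y_2)$. The first Dirichlet eigenvalue of $-\cL$ in $(0,\pi)\times\T$ is
then $\alpha^2-\alpha_*^2$. This eigenvalue depends continuously on
$(\alpha,U)$, and it vanishes on $\cM$, where $-\partial_1U$ is a positive
eigenfunction. Hence $(\alpha,U)=P_2$. The second case gives $P_1$.
\fin

\noindent{\bf Proof of Proposition \ref{curve}.}
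It remains to describe $\cM$ near $P_2$, the point $P_1$ being symmetric. If
$\sum_{n\ge0}\phi_n(y_2)\cos ny_1\in\cS$ is in the kernel of $\cL$ at $P_2$,
then $\phi_n''+f'(W)\phi_n=n^2\alpha_*^2\phi_n$. So $\phi_n=0$ for $n\ge2$,
and $\phi_1\in\R\psi$. Moreover $\phi_0=0$, because the even solutions for
$n=0$ are the multiples of $yW'+\kappa W$, which is unbounded. The kernel is
therefore spanned by $\phi_*=\psi(y_2)\cos y_1$, and
$\partial_\alpha\cL\,\phi_*=-2\alpha_*\phi_*$ is not in the range of $\cL$.

These are the hypotheses of the theorem of Crandall and Rabinowitz
\cite[Theorem 1.7]{CR}, whose only regularity requirement is the continuity
of $F_\alpha$, $F_U$ and $F_{\alpha U}$. It states that the solutions near
$P_2$ consist of the stripes $(\alpha,W(y_2))$ and of one continuous curve
$$\big(\alpha(s),U(s)\big),\qquad U(s)=W(y_2)+s\big(\phi_*+\xi(s)\big),
\qquad|s|<s_0,$$
with $\alpha(0)=\alpha_*$, $\xi(0)=0$ and $\xi(s)\perp\phi_*$. The function
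$\phi=\phi_*+\xi(s)$ solves
$$\alpha^2\partial_1^2\phi+\partial_2^2\phi+\phi\int_0^1f'(W+rs\phi)\,dr=0,$$
so it is bounded in $C^{2,\beta}$, and $\xi(s)\to0$ in $C^2$ as $s\to0$. By
evenness, $|\partial_i\xi(s)|\le o(1)|\sin y_i|$. Since
$\partial_1\phi_*=-\psi\sin y_1$, and since $W'\le-c\sin y_2$ and
$|\partial_2\phi_*|\le C\sin y_2$ for $y_2\in[0,\pi]$, a point of the curve
with $|s|$ small belongs to $\cM$ if and only if $s>0$.

This half-curve has finite length. Indeed, it solves $\widetilde F=0$, where
$$\widetilde F(s,\alpha,\xi)=s^{-1}F\big(\alpha,W+s(\phi_*+\xi)\big)$$
is $C^1$ for $s\ne0$. Along the curve, the differential of $\widetilde F$ in
$(\alpha,\xi)$ converges in norm, as $s\to0$, to the isomorphism
$(\dot\alpha,\dot\xi)\mapsto-2\alpha_*\dot\alpha\phi_*+\cL\dot\xi$, while
$$\partial_s\widetilde F=s^{-2}\big(f'(U)(U-W)-f(U)+f(W)\big)
=O(s^{\beta-1}).$$
Hence $|\alpha'(s)|+\|\xi'(s)\|_{W^{2,4}}\le Cs^{\beta-1}$, which is
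integrable at $0$.

By Lemmas \ref{onto} and \ref{compact}, $\overline\cM$ is thus a compact
one-dimensional manifold with exactly two boundary points, $P_1$ and $P_2$.
They are necessarily the endpoints of the same arc. This arc is $C^1$ in its
interior and has finite length in $\R\times W^{2,4}$. We parametrize it
proportionally to arc length and use $W^{2,4}\subset C^1$.
\fin

\subsection{An approximate solution}

We shall use $\alpha$ as a local wave number, in the manner of Whitham's
modulation theory \cite{W}. To keep the solution periodic, its spatial mean
must not depend on time. This is achieved in the following lemma.

\begin{lem}\label{family}
There is a Lipschitz map
$(X,S)\in\T\times\R\mapsto(\alpha,U)\in\R\times C^1(\T^2)$, whose values
solve (\ref{cell}), such that
$$c\le\alpha\le C,\qquad U(0)\ge c,\qquad\|U\|_{C^3}\le C,\qquad
\int_\T\Big(\alpha(X,S)-\frac12\Big)dX=0,$$
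and which equals $(\frac12,2^{-\kappa}W(y_1))$ for $S\le\frac13$ and
$(\frac12,W(y_2))$ for $S\ge\frac23$.
\end{lem}

\pf We extend the path of Proposition \ref{curve} to a Lipschitz path
$(\alpha^r,U^r)$, $r\in\R$, which lies on the first branch of (\ref{stripes})
for $r\le0$ and on the second one for $r\ge1$, with $\alpha^r=\frac12$ for
$r\notin(-1,2)$. Let $\zeta(r)=\min(1,\mbox{dist}(r,[0,1]))$. For $n\ge2$
large, set
$$r=r(X,S)=n(12S-6+\cos X),\qquad
s(S)=\frac{\int_\T(\frac12-\alpha^r)\,dX}{\int_\T\zeta(r)\,dX}.$$
For each $S$, the set where $-1<r<2$ has measure at most $Cn^{-1/2}$. Hence
$s$ is Lipschitz, vanishes for $S\notin(\frac13,\frac23)$, and satisfies
$|s|\le\frac12\min_r\alpha^r$ once $n$ is fixed large enough. We take
$\alpha=\alpha^r+s(S)\zeta(r)$, with $U=\alpha^\kappa W(y_1)$ where $r\le0$
and $U=U^r$ where $r\ge0$. All the properties follow, because $\alpha$ has
been modified only on the branches (\ref{stripes}), where it is a free
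parameter.
\fin

We now choose the duration of each step. Since (\ref{osg}) fails,
$\sum_j1/\sigma(2^j)<\infty$. Hence there is a summable sequence of positive
numbers $d_j$ such that
\begin{equation}\label{dj}
d_j\,\sigma(2^j)\to\infty,\qquad
\Phi\Big(\sum_{i>j}d_i\Big)\le2^{\kappa j/2}\quad\mbox{for large }j.
\end{equation}
(To get the second property, add $\tau_{j-1}-\tau_j$ to $d_j$, where $\tau_j$
decreases to $0$ slowly enough.) The sequence
$\delta_j=\sum_i2^{-|i-j|}d_i\ge d_j$ is summable too, and
$\frac12\le\delta_{j+1}/\delta_j\le2$. We set
$$k_j=2^j,\qquad m_j=\lceil\delta_j^{-1/2}\rceil,\qquad
t_{j_0}=0,\qquad t_{j+1}=t_j+\delta_j,\qquad T=\lim t_j.$$
The index $j_0$ will be taken large, and the constants $c,C$ do not depend on
it. We choose smooth functions $k(t)$ and $m(t)$ on $[0,T)$, monotone on each
$[t_j,t_{j+1}]$, with $k(t_j)=k_j$ and $m(t_j)=m_j$, and such that
\begin{equation}\label{slow}
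\frac{|k'|}k+\frac{|m'|}m\le Cm^2.
\end{equation}
Since $m_j=O(2^{j/2})$, and by (\ref{dj}), we have
\begin{equation}\label{small}
\frac mk+\frac{m^2}{\sigma(k)}\to0\quad\mbox{uniformly on }[t_j,t_{j+1}],
\mbox{ as }j\to\infty.
\end{equation}
In particular, these two ratios are as small as we wish on all of $[0,T)$ if
$j_0$ is large.

\begin{lem}\label{approx}
There exist a $C^2$ function $\bar u$ and a smooth vector field $\mathbf b$
on $\T^2\times[0,T)$ such that, with $\cD=\partial_t+\mathbf b\cdot\nabla$,
\begin{gather}
|\nabla^i\bar u|\le Ck^{\kappa+i}\ \ (i=0,1,2),\qquad
|\bar u_t-\Delta\bar u-f(\bar u)|\le Cmk^{\kappa+1},\label{a1}\\
|\mathbf b|\le Cm,\quad|\nabla\mathbf b|\le Cm^2,\quad
|\mathbf b_t|+|\Delta\mathbf b|\le Cm^2k,\quad
|\cD\bar u|\le Cm^2k^\kappa.\label{a2}
\end{gather}
Near $t=0$, $\bar u$ is a steady state of (\ref{model}) and $\mathbf b=0$.
Moreover, there is $c_1=c_1(p)>0$ such that, at each time and for each sign
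$\pm$,
\begin{equation}\label{thick}
\mbox{every disc of radius }C/k\mbox{ contains a disc of radius }c/k
\mbox{ where }\pm\bar u\ge c_1k^\kappa.
\end{equation}
\end{lem}

\pf We work on $[t_j,t_{j+1}]$, where $k(t)$ and $m(t)$ are comparable to
$k_j$ and $m_j$. In this proof only, we write $k,m,\delta$ for
$k_j,m_j,\delta_j$, and we set $\eps=m/k$. Note that $1/\delta\le m^2$.

Let $(\alpha^\eps,U^\eps)$ be the convolution in $(X,S)$ of the map of Lemma
\ref{family} with a nonnegative mollifier supported in the disc of radius
$\eps$. The bounds and the mean value condition of that lemma are preserved.
In $\R\times C^1(\T^2)$, the first derivatives of $(\alpha^\eps,U^\eps)$ in
$(X,S)$ are $O(1)$, and the second derivatives are $O(1/\eps)$. Since
$(\alpha,U)$ varies by $O(\eps)$ on the support of the mollifier and
$\partial_1^2U$ is bounded, the convolution of (\ref{cell}) gives
\begin{equation}\label{celleps}
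\|F(\alpha^\eps,U^\eps)\|_{L^\infty}\le C\eps.
\end{equation}
If $j$ is even, we put $X=mx_1$, $S=(t-t_j)/\delta$ and
\begin{gather*}
\Theta(X,S)=\int_0^X\Big(\alpha^\eps(X',S)-\frac12\Big)dX',\qquad
\vartheta=\frac{kx_1}2+\frac{\Theta(X,S)}\eps,\\
\bar u=k^\kappa U^\eps(\vartheta,kx_2;X,S),\qquad
\mathbf b=\Big(-\frac{\Theta_S}{m\delta\,\alpha^\eps},\,0\Big).
\end{gather*}
If $j$ is odd, we exchange the roles of $x_1$ and $x_2$. These functions are
$2\pi$-periodic, because $\Theta$ is periodic in $X$, and $m$ and $k/2$ are
integers. For even $j$, we have $\bar u=k_{j-1}^\kappa W(k_{j-1}x_1)$ near
$t_j$ and $\bar u=k_j^\kappa W(k_jx_2)$ near $t_{j+1}$, and $\mathbf b=0$
near both times. Consecutive steps therefore match.

We check the estimates for even $j$. We have
$\vartheta_{x_1}=k\alpha^\eps$ and
$|\vartheta_{x_1x_1}|+|\vartheta_t|\le Cmk$. Hence
\begin{align*}
k^{-\kappa}\bar u_t&=\vartheta_t\,\partial_1U^\eps+\delta^{-1}U^\eps_S
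=O(mk),\\
k^{-\kappa}\bar u_{x_1x_1}&=(k\alpha^\eps)^2\partial_1^2U^\eps
+\vartheta_{x_1x_1}\partial_1U^\eps+2mk\alpha^\eps\partial_1U^\eps_X
+m^2U^\eps_{XX}\\
&=(k\alpha^\eps)^2\partial_1^2U^\eps+O(mk).
\end{align*}
Together with (\ref{celleps}), this gives the last bound in (\ref{a1}); the
others follow in the same way from the chain rule. The function
$\Theta_S/\alpha^\eps$ and its derivative in $X$ are $O(1)$, while its
derivative in $S$ and its second derivative in $X$ are $O(1/\eps)$. This
gives the bounds on $\mathbf b$. The field $\mathbf b$ was chosen so that
$\cD\vartheta=0$. Therefore
$$k^{-\kappa}\cD\bar u=\delta^{-1}U^\eps_S+m\,\mathbf b_1U^\eps_X=O(m^2).$$
Finally, the points where $(\vartheta,kx_2)=(0,0)$ in $\T^2$ form a
$C/k$-net, and $\bar u\ge ck^\kappa$ at these points. The same is true for
$(\pi,\pi)$ and $-\bar u$. The gradient bound then yields (\ref{thick}).
\fin

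\subsection{The exact solution}

The error in (\ref{a1}) cannot be written as $(K-1)f(\bar u)$ with $K$
bounded, since it need not vanish on the nodal set of $\bar u$. We shall
solve (\ref{model}) exactly near that set, and stabilize the solution by a
feedback which acts only where $|\bar u|$ is large. Fix a smooth function
$\chi_0:\R\to[0,1]$, equal to $0$ on $[-1,1]$ and to $1$ outside $(-2,2)$.
For $0<\eta\le c_1/2$, let
$$\chi(x,t)=\chi_0\Big(\frac{\bar u(x,t)}{\eta\,k(t)^\kappa}\Big).$$

\begin{lem}\label{linear}
There exist $\eta_0>0$ and $C>0$, independent of $\eta$, such that the
following holds for $j_0$ large. Let $\Omega(t)$ be $mk^{\kappa-1}$ or
$m^2k^\kappa$, let $\Lambda>0$ and $T'<T$. If $z$ is continuous on
$\T^2\times[0,T']$, $z(0)=0$, and
$$|z_t-\Delta z+k^2\chi z|\le k^2\big(\eta_0|z|+\Lambda\Omega\big),$$
then $|z|\le C\Lambda\Omega$ on $\T^2\times[0,T']$.
\end{lem}

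\pf Let $\mathcal P(t,s)$ be the propagator of $\partial_t-\Delta+k^2\chi$.
It preserves positivity, and $w(t)=\mathcal P(t,s)1$ satisfies
$\exp(-\int_s^tk^2)\le w\le1$. Suppose that $\int_s^tk^2=1$. By (\ref{slow})
and (\ref{small}), $k$ is comparable to $k(s)$ on $[s,t]$, and $t-s$ is
comparable to $k(s)^{-2}$. Since $\chi=1$ on the small discs in
(\ref{thick}), the explicit form of the heat kernel gives
$$1-w(t)\ge\int_s^{\frac{s+t}2}e^{(t-r)\Delta}\big(k^2\chi w\big)(r)\,dr
\ge c.$$
By iteration, there are $c_2,C_2>0$, independent of $\eta$, such that
$$\|\mathcal P(t,s)\|_{L^\infty\to L^\infty}
\le C_2\exp\Big(-2c_2\int_s^tk^2\Big),\qquad0\le s\le t<T.$$
For $j_0$ large, (\ref{slow}) and (\ref{small}) also give
$\Omega(s)\le\Omega(t)\exp(c_2\int_s^tk^2)$. By the Duhamel formula,
$Y=\sup|z|/\Omega$ satisfies $Y\le\frac{C_2}{c_2}(\eta_0Y+\Lambda)$. It
suffices to take $\eta_0=c_2/(2C_2)$.
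\fin

\noindent{\bf Proof of Theorem \ref{t2}.}
We fix $\eta=\eta(p)\le c_1/2$ such that $p(3\eta)^{p-1}\le\eta_0$. Let $u$
be the maximal classical solution on $\T^2$ of
\begin{equation}\label{loop}
u_t-\Delta u=\cN:=(1-\chi)f(u)+\chi\big(f(\bar u)-k^2(u-\bar u)\big),\qquad
u(0)=\bar u(0),
\end{equation}
and let $v=u-\bar u$. By uniqueness, $v=0$ near $t=0$.

\medskip
\noindent{\it Step 1: Bounds on $v$.}
As long as $|v|\le\frac\eta2k^\kappa$, we have $|u|,|\bar u|\le3\eta
k^\kappa$ wherever $\chi<1$. Since $\kappa(p-1)=2$, it follows that
\begin{equation}\label{pot}
(1-\chi)f'(u)\le\eta_0k^2,\qquad(1-\chi)|f(u)-f(\bar u)|\le\eta_0k^2|v|.
\end{equation}
By (\ref{a1}) and (\ref{loop}), we get
$|v_t-\Delta v+k^2\chi v|\le\eta_0k^2|v|+Cmk^{\kappa+1}$. Lemma \ref{linear}
gives
\begin{equation}\label{v0}
|v|\le Cmk^{\kappa-1}.
\end{equation}
For $j_0$ large, this is at most $\frac\eta4k^\kappa$. By continuity, $u$
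exists on $[0,T)$, and (\ref{pot}) and (\ref{v0}) hold there.

On the interval $[\max(0,t-k(t)^{-2}),t]$, the functions $k$ and $m$ vary by
bounded factors. We differentiate the Duhamel formula on this interval. From
(\ref{v0}) and $|v_t-\Delta v|\le Cmk^{\kappa+1}$, we obtain the first bound
in
\begin{equation}\label{v1}
|\nabla v|\le Cmk^\kappa,\qquad|\nabla^2u|\le Ck^{\kappa+2}.
\end{equation}
It implies $|\nabla u|\le Ck^{\kappa+1}$ and $|\nabla\cN|\le Ck^{\kappa+3}$.
The same argument, applied to $\nabla u$, gives the second bound.

\medskip
\noindent{\it Step 2: The derivative along $\mathbf b$.}
Since $\cN$ is a $C^1$ function of $(x,t,u)$, we can differentiate
(\ref{loop}) once. The function $z=\cD u$ is continuous, vanishes at $t=0$,
and satisfies, in the sense of distributions,
$$z_t-\Delta z=\cD\cN+(\mathbf b_t-\Delta\mathbf b)\cdot\nabla u
-2\nabla\mathbf b:\nabla^2u,$$
where
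\begin{align*}
\cD\cN={}&\big((1-\chi)f'(u)-k^2\chi\big)z
+\big(f(\bar u)-f(u)-k^2v\big)\cD\chi\\
&+\chi\big((f'(\bar u)+k^2)\cD\bar u-2kk'v\big).
\end{align*}
By (\ref{slow}) and (\ref{a2}), $|\cD\chi|\le Cm^2$. Using also (\ref{pot}),
(\ref{v0}) and (\ref{v1}), we find
$$|z_t-\Delta z+k^2\chi z|\le\eta_0k^2|z|+Cm^2k^{\kappa+2}.$$
Lemma \ref{linear} gives $|\cD u|\le Cm^2k^\kappa$, and consequently
\begin{equation}\label{Dv}
|\cD(k^{-\kappa}\bar u)|+|\cD(k^{-\kappa}v)|\le Cm^2.
\end{equation}

\medskip
\noindent{\it Step 3: The coefficient $K$.}
The function
$$\Xi(s,s')=\chi_0\Big(\frac s\eta\Big)\,
\frac{f(s)-f(s+s')-s'}{f(s+s')},$$
taken to be $0$ for $|s|\le\eta$, is smooth on
$\R\times[-\frac\eta2,\frac\eta2]$, and $\Xi(s,0)=0$. We define
$$K=1+\Xi\big(k^{-\kappa}\bar u,\,k^{-\kappa}v\big)\quad\mbox{for }t<T,
\qquad K(\cdot,T)=1.$$
Then $\cN=Kf(u)$, so $u$ solves (\ref{eq}) with $g\equiv0$. For bounded $s$,
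we have $|\Xi|+|\partial_s\Xi|\le C|s'|$ and $|\partial_{s'}\Xi|\le C$. Thus
(\ref{v0}) and (\ref{v1}) give the first two bounds in
\begin{equation}\label{K}
|K-1|\le C\frac mk,\qquad|\nabla K|\le Cm,\qquad|K_t|\le Cm^2.
\end{equation}
The third one follows from (\ref{Dv}) and
$K_t=\cD K-\mathbf b\cdot\nabla K$.

\medskip
\noindent{\it Step 4: Conclusion.}
By (\ref{small}), (\ref{K}) and $m\ge1$, we have for $j_0$ large
$$|K-1|\le\min\Big(\frac12,\,\frac14\mu\Big(\frac1k\Big)\Big),\qquad
|\nabla K|+|K_t|\le\frac14\sigma(k).$$
Take two points with $r=|x-x'|+|t-t'|>0$, and let $t_*$ be the first time at
which $k\ge1/r$. Before $t_*$, the function $K$ is Lipschitz with constant
$\frac14\sigma(1/r)=\frac{\mu(r)}{4r}$. From $t_*$ on, $|K-1|\le\frac14\mu(r)$,
because $k$ is nondecreasing. Cutting the segment between the two points at
time $t_*$ if necessary, we get $|K(x,t)-K(x',t')|\le\frac34\mu(r)$. This
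proves i).

For $t\in[t_j,t_{j+1}]$, we have $T-t\ge\sum_{i>j}d_i$, so that
$\Phi(T-t)\le k^{\kappa/2}$ by (\ref{dj}). By (\ref{thick}) and (\ref{v0}),
every disc of radius $C/k$ contains points where
$u\ge\frac{c_1}2k^\kappa$ and points where $u\le-\frac{c_1}2k^\kappa$. This
proves ii).

Finally, wherever $K\ne1$ we have $ck^\kappa\le|u|\le Ck^\kappa$. At such
points, $|u|^{\frac{p+1}2}\ge ck^{\frac{p+1}{p-1}}\ge k>1$ for $j_0$ large.
Hence the function
$$a=\frac{(K-1)\,|u|^{\frac{p-1}2}}{\sqrt{\sigma\big(1+|u|^{\frac{p+1}2}\big)}}$$
is continuous for $t<T$, vanishes where $|u|\le1$, and satisfies
$|a|\le Cm/\sqrt{\sigma(k)}$ by (\ref{K}). By (\ref{small}), this bound is at
most $1$ for $j_0$ large, and it tends to $0$ as $t\to T$. This proves iii)
and completes the proof of Theorem \ref{t2}.
\fin

\end{document}
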